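\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\sO}{\mathcal O}
\newcommand{\sje}{\mathcal{JE}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Correspondences and generic Torelli\\ for elliptic surfaces}
\author{Claude}
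\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a very general Jacobian elliptic surface of geometric genus at
least two and of any irregularity, and let $Y$ be an arbitrary elliptic
surface. We prove that every morphism between their transcendental
$\Q$-Hodge structures comes from an algebraic correspondence that respects
the fibrations. It follows that the Hodge conjecture holds for $X\times Y$,
and that $X$ is determined among all Jacobian elliptic surfaces by its
unpolarized transcendental $\Q$-Hodge structure.
\end{abstract}
AMS classification: 14C34, 14C30, 14J27.

\section{Introduction}\label{intro}

Surfaces in this paper are smooth and projective over $\C$. Given $h$ and
$q$ with $\chi=h+1-q\ge 1$, let $\sje_{h,q}$ be the stack of Jacobian
elliptic surfaces $X\to C$ that have geometric genus $h$, irregularity $q$
and no singular fibres other than $I_1$. Their $j$-invariants have degree
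$n=12\chi$ and they depend on $N=10\chi+2q-2$ moduli. A very general member
of $\sje_{h,q}$ will mean a very general member of any of its components.

Generic Torelli with integer coefficients was proved for these surfaces by
Chakiris \cite{Ch} when $q=0$ and $h\ge2$, and by Shepherd-Barron
\cite{SB1} when $8h>10(q-1)$ and $h\ge q+3$. In \cite{SB2} Shepherd-Barron
allowed denominators: if
\begin{equation}\label{old}
8h>10(q-1),\quad h\ge q+3\quad\textrm{and}\quad q\ge2,
\end{equation}
then the polarized $\Q$-Hodge structure of a very general member of
$\sje_{h,q}$ distinguishes it from the other members. No such result holds
for $h=1$, where the period map is dominant. This is classical for K3
surfaces and is due to Engel, Greer and Ward \cite{EGW} for $q=1$. In those
two cases rational Hodge isometries are algebraic, by Buskin \cite{Bu} and
by Alexeev and Zhang \cite{AZ}.

Here we replace (\ref{old}) by the single condition $h\ge 2$. We also
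replace isometries between two members of one family by arbitrary morphisms
to the cohomology of an arbitrary elliptic surface $Y\to C'$, which can have
any invariants and any singular fibres and need not have a section.

Write $T(X)\subseteq H^2(X,\Q)$ for the orthogonal complement of the
N\'eron--Severi group. A \emph{fibred correspondence} is a $\Q$-linear
combination of irreducible $2$-dimensional subvarieties of $X\times Y$, none
of which dominates $C\times C'$. A linear map from a subspace of $H^2(X,\Q)$
to $H^2(Y,\Q)$ is \emph{fibred} if such a correspondence induces it. On
$T(X)$ these are the maps that can be built from base changes, fibrewise
isogenies and traces.

Suppose that $h\ge2$ and that $X$ is very general in $\sje_{h,q}$. We prove
the following statements for \emph{every} elliptic surface $Y$.
\begin{enumerate}
\item Every morphism of $\Q$-Hodge structures $\psi:T(X)\to T(Y)$ is fibred
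(Theorem \ref{main}). Hence the Hodge conjecture holds for $X\times Y$
(Corollary \ref{hodge}).
\item If $\psi\ne0$ and the $j$-invariant of $Y$ has degree less than
$n(n-1)$, then $\psi$ is a rational multiple of the pull-back along a
dominant rational map $Y\dashrightarrow X$ (Theorem \ref{dominant}). The
bound is sharp.
\item If $\psi\ne 0$ and $p_g(Y)\le h$, in particular if $T(Y)\cong T(X)$,
then the Jacobian of $Y$ is isomorphic to $X$ (Corollary \ref{torelli}).
\end{enumerate}

Theorem \ref{main} needs only two moduli and puts no restriction on the
singular fibres of $X$. It concerns families in which two branch points of
the $j$-invariant move freely and can collide so as to give the base curve a
node, as happens for fibre sums. We then say that the family has a
\emph{neck}. In Section \ref{example} we use the Gauss--Eisenstein pencils
of \cite{SB2} to construct a family with eight moduli, and without a neck,
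for which the conclusion is false. We do not know whether there are such
examples with more moduli.

The starting point is the discovery in \cite{SB1} that moving one branch
point changes the periods by a tensor of rank one. We lift this from
cohomology to differential forms and obtain a linear system of differential
equations. It is akin to the systems of Euler--Darboux type that Kokotov and
Korotkin \cite{KK} derived from Rauch's formulae. When $h\ge2$ a morphism of
variations of Hodge structure produces algebraic solutions of this system,
and the main step (Proposition \ref{solutions}) identifies those that branch
along a given curve. The use of \cite{CDK} to spread out a morphism follows
Voisin \cite{Vo}, and the use of nodal degenerations to control isogenies
goes back to Bardelli and Pirola \cite{BP}.

We shall often use the fact that a morphism defined on a Hodge substructure
of $T(X)$ is determined by its effect on holomorphic $2$-forms. Jacobian
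surfaces are taken to be relatively minimal, $j_X$ is the $j$-invariant of
$X$, $X_P$ is the fibre over $P$ and $\fH$ is the upper half plane.

\section{Fibred correspondences}

Let $f:X\to C$ be Jacobian, with $j_X$ non-constant. A \emph{marking} of a
smooth fibre $X_P$ is a basis $(e_1,e_2)$ of $H_1(X_P,\Q)$ whose period
ratio $\tau=\int_{e_2}/\int_{e_1}$ lies in $\fH$. Its \emph{lattice} is
$H_1(X_P,\Z)$, regarded as a subgroup of $\Q^2$, and it is \emph{integral}
if this lattice is $\Z^2$. A \emph{sheet} of $X$ over a disc $U\subset\fH$
is a holomorphic map $P:U\to C$ together with a flat marking of the fibres
$X_{P(\tau)}$ whose period ratio is $\tau$. On a sheet, integration along
the fibres attaches to a holomorphic $2$-form $\omega$ a function
$F_\omega=F^P_\omega$ with
$$\int_{e_1}\omega=F_\omega\,d\tau,\qquad
\int_{e_2}\omega=\tau F_\omega\,d\tau .$$
Multiplying the marking by $r\in\Q^*$ multiplies $F_\omega$ by $r$. Over a
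general small disc there are $2\deg j_X$ sheets with a given lattice. They
are permuted by analytic continuation in the complement of a discrete subset
of $\fH$.

\begin{lemma}\label{criterion}
Suppose that $Y\to C'$ is also Jacobian, with $j_Y$ non-constant, that
$V\subseteq T(X)$ is a Hodge substructure and that $\psi:V\to T(Y)$ is a
morphism. Then $\psi$ is fibred if and only if there are an integral sheet
$Q$ of $Y$, finitely many sheets $P_k$ of $X$ over the same disc and
$r_k\in\Q$ such that
\begin{equation}\label{sum}
F^Q_{\psi\omega}=\sum_k r_kF^{P_k}_\omega\qquad
\textrm{for all }\omega\in V^{2,0}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Z$ be an irreducible fibred correspondence. It kills $H^{2,0}(X)$
unless it dominates both $X$ and $Y$, and in that case it lies over a curve
$D\subset C\times C'$ that dominates both factors. Its fibre over a general
point $(P,Q)$ of $D$ defines a morphism of Hodge structures
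$\theta:H_1(Y_Q,\Q)\to H_1(X_P,\Q)$, and
$\int_eZ_*\omega=\sum\int_{\theta e}\omega$, where the sum is over the
points of $D$ above $Q$. Each $\theta$ either vanishes or takes a marking to
a marking with the same period ratio. This gives (\ref{sum}).

Conversely, assume (\ref{sum}). Up to an integer multiple, the
identification of the markings is an isogeny
$Y_{Q(\tau)}\to X_{P_k(\tau)}$. So $j_Y(Q)$ and $j_X(P_k)$ satisfy a modular
equation, and the maps $Q\mapsto P_k$ and the isogenies are defined
algebraically on some finite cover $D$ of $C'$. We get dominant rational
maps $\alpha_k:Y_D\dashrightarrow X$ and $\beta:Y_D\dashrightarrow Y$ that
take fibres to fibres, and $\beta^*\psi$ is a $\Q$-linear combination of the
$\alpha_k^*$. Now apply $\beta_*$.
\end{proof}

\begin{lemma}\label{closed}
Let $\{X_s\}$ and $\{Y_s\}$ be smooth projective families of elliptic
surfaces over a variety, and let $\psi$ be a flat map from a local subsystem
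of $\{H^2(X_s,\Q)\}$ to $\{H^2(Y_s,\Q)\}$. Then the set of $s$ for which
$\psi_s$ is fibred is a countable union of closed subvarieties.
\end{lemma}
\begin{proof}
An effective $2$-cycle is fibred exactly when its intersection number with a
product of two fibres is zero. So pairs $(Z_1,Z_2)$ of such cycles are
parametrized by countably many Chow varieties, each proper over the base.
For each integer $m>0$ the condition that $Z_1-Z_2$ induce $m\psi$ is open
and closed on them.
\end{proof}

\section{Hurwitz families}\label{hurwitz}

Fix a finite set $\Sigma\subset\PP^1$ containing $0$, $1728$ and $\infty$.
Suppose that $X\to C$ is Jacobian, that $n=\deg j_X>0$ and that the singular
fibres lie over $\Sigma$. Suppose also that over $\PP^1-\Sigma$ the map
$j_X$ has $r\ge2$ ramification points $a_1,\dots,a_r$, which are simple and
have distinct images $t_1,\dots,t_r$.

Choose a family $E$ of elliptic curves over $\PP^1-\Sigma$ with $j(E_t)=t$.
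The pairs consisting of a point $P$ and an isomorphism
$X_P\cong E_{j_X(P)}$ form a cover of $\PP^1-\Sigma$ of degree $2n$. This
cover and its involution $-1$ determine $X$. Its monodromy consists of
signed permutations of $n$ letters, and the local monodromy at $t_i$ is the
reflexion in a root of $D_n$. By Riemann's existence theorem, moving the
$t_i$ gives a smooth projective family $\{X_s\to C_s\}_{s\in S}$, where $S$
is a connected finite \'etale cover of the space of $r$-tuples of distinct
points of $\PP^1-\Sigma$. We call this a \emph{Hurwitz family}. Note that
$S$ is affine.

The family has a \emph{neck} if, for some $s$ and some numbering of the
$t_i$, there is a disc in $\PP^1-\Sigma$ that contains $t_1$ and $t_2$ but
no other $t_i$, and over which the monodromy group has order $2$. The
points $a_1,a_2$ then lie on an annulus in $C_s$ that is a double cover of
the disc, and over this annulus $X_s$ is the pull-back of $E$.

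\begin{lemma}\label{necks exist}
A dense open substack of $\sje_{h,q}$ is covered by finitely many Hurwitz
families with $\Sigma=\{0,1728,\infty\}$ and $r=N$. If $h\ge1$ then each of
them has a neck.
\end{lemma}
\begin{proof}
By the Riemann--Hurwitz formula for $j_X$, the locally defined form $d\tau$
has $N$ zeroes. Near one of them $X$ is pulled back from $\fH$ by a map
$\tau=\tau_0+z^e$. Replace this by a general nearby polynomial and glue
again. This deforms $X$ so that the zeroes become simple, with distinct
$j$-invariants outside $\Sigma$. There are only finitely many covers with
given degree and branch points, so the first statement follows.

Suppose that $q>\chi+1$, so that $N>n$. A disc containing all the $t_i$
gives a sequence of $N$ reflexions in the Weyl group $W(D_n)$, whose product
is also a product of at most $n$ reflexions. By \cite{LR}, Corollary 1.4, a
factorization into reflexions in a finite real reflexion group that is not
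of minimal length can be changed by braid moves so that its first two terms
are equal. This gives a neck.

Suppose that $q\le\chi+1$. Then $H^1(C,L^4)=H^1(C,L^6)=0$ for every $L$ of
degree $\chi$, so the Weierstrass data form an irreducible family and it is
enough to find one neck. Start with the disjoint union of $\chi$ general
rational elliptic surfaces. In the associated cover of $\PP^1-\Sigma$ insert
$h=(\chi-1)+q$ pairs of new branch points, with the same reflexion at both
members of each pair, so as to make the base curve connected. Nothing has
changed near $\Sigma$, and there are now $8\chi+2h=N$ branch points outside
$\Sigma$. So the new surface lies in $\sje_{h,q}$.
\end{proof}

\begin{lemma}\label{Dn}
Let $X$ belong to one of the families of Lemma \ref{necks exist}, and let
$\widetilde C\to\fH$ be the cover of degree $2n$ formed by the integrally
marked fibres. It is branched only over the points with $j$-invariant some
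$t_i$, and its monodromy group is $W(D_n)$. The monodromy group of $X\to C$
is $SL_2(\Z)$.
\end{lemma}
\begin{proof}
The branching comes from the zeroes of $d\tau$, which are the $a_i$. The
group $SL_2(\Z)$ permutes the components of $\widetilde C$ transitively.
Since the singular fibres have type $I_1$, the element
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ preserves every
sheet over $\operatorname{Im}\tau\gg0$, and so every component. Its normal
closure is $SL_2(\Z)$, so $\widetilde C$ is connected. This is equivalent to
the last statement.

As $\fH$ is simply connected, the monodromy group of $\widetilde C\to\fH$ is
generated by reflexions in roots of $D_n$. It is transitive on the $2n$
signed letters. So, after changes of sign, it contains $\mathfrak S_n$ and
one further reflexion, and it equals $W(D_n)$.
\end{proof}

We need a second kind of family. Let $M$ be the compact modular curve of
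level $3$. A \emph{level family} is obtained by pulling back the universal
elliptic curve along an algebraic family of connected Galois covers of $M$
with a fixed group $\Gamma$. We require that the branch points and the cusps
together form a set of constant cardinality.

In both kinds of family a sheet extends to nearby values of the parameter
$s$. So if $\omega$ is a local section of the bundle $H^{2,0}$ then
$F_\omega$ is a function of $(\tau,s)$. A vector field $\partial$ on the
base will act on it with $\tau$ held fixed, and $\nabla$ will be the
Gauss--Manin connexion.

\begin{lemma}\label{lift}
Let $\omega,\omega'$ be local sections of $H^{2,0}$. If
$\partial F_\omega=F_{\omega'}$ then $\nabla_\partial\omega=\omega'$. In a
level family the converse holds.
\end{lemma}
\begin{proof}
Delete from the base curve the zeroes of $d\tau$ and the points with
singular fibre, and call the result $C^0$. The orthogonal complement of the
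zero section and the components of the fibres injects into
$H^1(C^0,R^1f_*\C)$. There $\omega$ is represented by
$(F_\omega\,d\tau,\tau F_\omega\,d\tau)$, and so
$\nabla_\partial\omega-\omega'$ is represented by $(F\,d\tau,\tau F\,d\tau)$,
where $F=\partial F_\omega-F_{\omega'}$. This proves the first statement.

If this class vanishes then there is a holomorphic section $(g_1,g_2)$ of
$R^1f_*\C\otimes\sO_{C^0}$ with $dg_1=F\,d\tau$ and $dg_2=\tau F\,d\tau$.
Put $G=\tau g_1-g_2$, so that $d^2G/d\tau^2=F$. Under changes of integral
marking $G$ has weight $-1$, so $G^{12}\eta(\tau)^{24}$ is a function on
$C^0$, where $\eta$ is Dedekind's function. At a ramification point $b$ of
index $e$ we have
\begin{equation}\label{puiseux}
F_\omega=\sum_{k\ge1}c_k(s)\,(\tau-\tau_b(s))^{k/e-1}.
\end{equation}
So $F$ involves only exponents $\ge 1/e-2$, and $G$ is bounded. At a cusp
$F$ decays exponentially in $\operatorname{Im}\tau$, so $G=O(|\tau|)$.
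Therefore $G^{12}\eta^{24}$ is holomorphic on the complete curve and
vanishes at the cusps. So $G=0$ and $F=0$.
\end{proof}

Return to a Hurwitz family and choose an integral marking near each $a_i$.
The functions $x_i=\tau(a_i)$ are local co-ordinates on $S$. Write
$\partial_i$ and $\nabla_i$ for the corresponding derivatives, and
$\eps_i(\omega)$ for the coefficient of $(\tau-x_i)^{-1/2}$ in the expansion
(\ref{puiseux}) at $a_i$. So $\eps_i(\omega)=0$ exactly when $\omega$
vanishes along $X_{a_i}$. Let $F^-_\omega$ be the odd part of $F_\omega$ at
$a_1$, that is, half the difference of its values on the two sheets that
meet there. Say that $\omega$ is \emph{even} if $F^-_\omega=0$.

The first two parts of the next lemma are a form of the calculation of the
derivative of the period map in \cite{SB1}.

\begin{lemma}\label{rauch}
Let $\omega,\omega'$ be local sections of $H^{2,0}$.
\begin{enumerate}
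\item $\partial_iF_\omega$ belongs to a $2$-form that is holomorphic away
from $X_{a_i}$. It is holomorphic everywhere if and only if
$\eps_i(\omega)=0$, and if this holds identically then
$\partial_iF_\omega=F_{\nabla_i\omega}$.
\item The cup product $\nabla_1^2\omega\cdot\omega'$ is a non-zero constant
times $\eps_1(\omega)\eps_1(\omega')$.
\item A sub-bundle of $H^{2,0}$ that is killed by $\eps_1$ and preserved by
$\nabla_1$ consists of even forms.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) When only $x_i$ varies, the family is a product away from a
neighbourhood of $X_{a_i}$, compatibly with $\tau$. At $a_i$ differentiate
(\ref{puiseux}), and then apply Lemma \ref{lift}.

(2) The class $\nabla_1^2\omega$ is represented by
$(\partial_1^2F_\omega\,d\tau,\tau\partial_1^2F_\omega\,d\tau)$, whose only
pole is at $a_1$ and has no residue. Let $(g_1,g_2)$ be a primitive near
$a_1$. Cutting it off and applying Stokes' theorem gives the usual formula
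for forms of the second kind:
$$\nabla_1^2\omega\cdot\omega'=\pm2\pi\sqrt{-1}\,
\operatorname{Res}_{a_1}\big((\tau g_1-g_2)F_{\omega'}\,d\tau\big).$$
Since $\tau g_1-g_2=\eps_1(\omega)(\tau-x_1)^{-1/2}+O(1)$, the residue is
$2\eps_1(\omega)\eps_1(\omega')$.

(3) If $\omega$ is a section and $F^-_\omega$ has leading term
$c(s)(\tau-x_1)^{k-1/2}$, then $\eps_1(\nabla_1^k\omega)$ is a non-zero
multiple of $c(s)$, by (1).
\end{proof}

Let $\HH^+$ be the largest sub-variation of $\Q$-Hodge structure of
$\{H^2(X_s,\Q)\}$ whose holomorphic $2$-forms are all even. Let $\TT$ be its
orthogonal complement and put $\sF=\TT^{2,0}$. Since $\HH^+$ contains an
ample class, the cup product polarizes $\TT$, up to sign. From here until
the end of Section \ref{morphisms} we assume that
\begin{equation}\label{assume}
\begin{gathered}
\textrm{the family has a neck and, for general $s$,}\\
\textrm{the even forms have codimension at least $2$ in $H^{2,0}(X_s)$.}
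\end{gathered}
\end{equation}
On a neck the same two sheets meet at $a_1$ and at $a_2$, so these points
play symmetric roles and an even form vanishes along both fibres. In
particular, the second half of (\ref{assume}) is automatic if
$\chi(\sO_X)\ge3$, since then $K_X$ is the pull-back of a very ample class
on $C$.

\begin{lemma}\label{irreducible}
\begin{enumerate}
\item The variation $\TT$ is irreducible over every connected \'etale
$S$-scheme $S'$.
\item If $s$ is very general then $\TT_s$ is a simple Hodge substructure of
$T(X_s)$. It equals $T(X_s)$ if there are no non-zero even forms.
\item At a general point, $\eps_1$ and $\eps_2$ are linearly independent on
$\sF$.
\item If $h\ge2$ then the families of Lemma \ref{necks exist} have no
non-zero even forms and satisfy (\ref{assume}).
\end{enumerate}
\end{lemma}
\begin{proof}
(1) After shrinking and passing to a Galois closure, we can suppose that
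$S'$ is a Galois cover of an open subset of $S$. The analogue of $\HH^+$
over $S'$ is invariant under the Galois group, so it is the pull-back of
$\HH^+$. If $\TT=\TT_1\oplus\TT_2$ is an orthogonal decomposition over $S'$
then, by Lemma \ref{rauch}(2), $\eps_1$ vanishes on one of the bundles
$\TT_k^{2,0}$. By Lemma \ref{rauch}(1) and (3), that summand lies in
$\HH^+$. So it is zero.

(2) At a very general point the N\'eron--Severi group spans the fibre of a
sub-variation of type $(1,1)$, which lies in $\HH^+$. Also, every Hodge
endomorphism there is invariant under a subgroup of finite index in the
monodromy group (\cite{De72}, Proposition 7.5). Now use (1).

(3) Work near a neck. By Lemma \ref{rauch} and symmetry, neither $\eps_1$
nor $\eps_2$ vanishes identically on $\sF$. Suppose that on some open set
they have the same kernel $\sK\subset\sF$. For a section $\omega$ of $\sK$
we have
$$\partial_2F_{\nabla_1\omega}=\partial_2\partial_1F_\omega
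=\partial_1F_{\nabla_2\omega}.$$
The $2$-form on the right has no pole along $X_{a_2}$, so
$\eps_2(\nabla_1\omega)=0$. Thus $\nabla_1$ preserves $\sK$, which therefore
consists of even forms. This contradicts (\ref{assume}).

(4) If $\omega$ is even then the $\Q$-linear relations between the $n$
functions $\pm F^P_\omega$ on the integral sheets form a non-zero
subrepresentation of $\Q^n$ under $W(D_n)$. Since $\Q^n$ is irreducible,
$\omega=0$.
\end{proof}

\section{Necks}\label{necks}

After moving $t_1$ and $t_2$ together we can identify the disc in the
definition of a neck with a small round disc $\Delta\subset\fH$. Fix
$t_3,\dots,t_r$ and let $x=x_1$ and $y=x_2$ vary in $\Delta$, with $x\ne y$.
This traces out a connected $2$-dimensional submanifold $\Omega\subset S$,
which we call a \emph{slice}. It is a finite cover of the complement of the
diagonal in $\Delta^2$. The annulus is given by
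$$w^2=(\tau-x)(\tau-y),\qquad\tau\in\Delta,$$
it carries an integral marking $(e_1,e_2)$, and the rest of the surface does
not vary. On the annulus $F^-_\omega=f_\omega/w$, where $f_\omega$ is
holomorphic for $\tau\in\Delta$.

Suppose that $\nu$ is holomorphic on a disc $\Delta'\subseteq\Delta$ that
contains $x$ and $y$. Put
$$J_\nu(\omega)=\oint F^-_\omega\,\nu\,d\tau,$$
where the contour encloses $x$ and $y$. For example, $J_1$ and $J_\tau$ are
the periods over the tori $\delta_1,\delta_2$ that $e_1,e_2$ sweep out above
the core of the annulus. When $y$ travels once around $x$ the annulus
undergoes the square of a Dehn twist. The resulting diffeomorphism of $X_s$
is supported over the annulus. Therefore
\begin{equation}\label{PL}
\textrm{a class in $\TT_s$ that vanishes on $\delta_1$ and $\delta_2$ is
invariant on $\Omega$.}
\end{equation}

\begin{lemma}\label{complete}
If $J_\nu$ vanishes on $\sF$ over a non-empty open subset of $\Omega$ then
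$\nu=0$.
\end{lemma}
\begin{proof}
Since $J_\nu$ kills even forms, it vanishes on all of $H^{2,0}$ there. The
equation of the annulus extends the family of curves $C$, with the line
bundle $L=f_*\omega_{X/C}$, over $\Delta^2$. When $x=y$ the curve has one
node. Every component of its normalization carries an elliptic surface with
non-constant $j$-invariant, so $L$ has positive degree on it. It follows
that $H^1(\omega_C\otimes L)=0$ and that $\omega_C\otimes L$ has a section
that does not vanish at the node.

So $H^{2,0}=H^0(\omega_C\otimes L)$ extends to a vector bundle on
$\Delta^2$. Over $(\Delta')^2$ the functional $J_\nu$ is a holomorphic
section of the dual bundle, and so it vanishes identically. At $x=y$ its
value on the section just found is a non-zero multiple of $\nu(x)$.
\end{proof}

Now work on a small bidisc in $\Omega$ on which $\eps_1$ and $\eps_2$ are
everywhere independent on $\sF$, and choose a section $\omega_0$ of $\sF$
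with $\eps_1(\omega_0)=1$ and $\eps_2(\omega_0)=0$. A \emph{solution} is a
holomorphic linear form $u$ on $\sF$, possibly multi-valued and singular
along a curve, such that for $i=1,2$
\begin{equation}\label{system}
\partial_i\big(u(\omega)\big)=u(\nabla_i\omega)\quad
\textrm{for every local section $\omega$ of $\sF\cap\ker\eps_i$.}
\end{equation}
It is \emph{algebraic} if $u(\omega)$ is an algebraic function of $j(x)$ and
$j(y)$ for every algebraic section $\omega$ of $\sF$ over $S$.

For fixed $c\in\Delta$ the form $\omega\mapsto F^-_\omega(c)$ is a solution,
by Lemma \ref{rauch}(1). It is algebraic because, up to a constant,
$F_\omega(c)$ is the value at a point over $j(c)$ of the ratio of $\omega$
to the pull-back of a fixed algebraic $2$-form on $E$.

\begin{lemma}\label{leading}
Let $u=g^\alpha u_0$ be a non-zero solution, where $\alpha\notin\Z$, $u_0$
is holomorphic and $g$ is a reduced equation of a smooth connected curve
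$D$.
\begin{enumerate}
\item One of $x,y$ is constant on $D$.
\item If $g=x-c$ and $u_0(\omega_0)$ vanishes at one point of $D$, then
$u_0$ vanishes on $D$. In particular, $u(\omega_0)$ does not vanish
identically on any line $y=y_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The terms of order $\alpha-1$ in (\ref{system}) show that, along $D$, the
form $(\partial_ig)u_0$ kills $\ker\eps_i$. For (1) we can increase $\alpha$
so that $u_0|_D\ne0$. The two kernels span $\sF$, so one of
$\partial_1g,\partial_2g$ vanishes on $D$.

In (2) we get $u_0|_D=k(y)\eps_1$, where $k=u_0(\omega_0)|_D$. Then
(\ref{system}), with $i=2$ and $\omega=\omega_0$, gives the linear equation
$k'=\eps_1(\nabla_2\omega_0)k$. So $k$ vanishes everywhere if it vanishes
somewhere. For the last statement, divide $u_0$ by the highest possible
power of $x-c$.
\end{proof}

\begin{proposition}\label{solutions}
Let $u=(x-c)^\alpha u_0$ be an algebraic solution near $(c,y_0)$, where
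$-1<\alpha<0$ and $u_0$ is holomorphic. If $\alpha\ne-1/2$ then $u=0$. If
$\alpha=-1/2$ then $u(\omega)=\lambda F^-_\omega(c)$ for a constant
$\lambda$.
\end{proposition}
\begin{proof}
If $\alpha=-1/2$, subtract a multiple of $F^-_\omega(c)$ so as to make
$u_0(\omega_0)$ vanish at $(c,y_0)$. By Lemma \ref{leading}(2) this replaces
$\alpha$ by $1/2$. So, putting $\beta=\alpha+1/2$, we must prove that $u=0$
when either $0<|\beta|<1/2$ or $\beta=1$. Translate the variables so that
$c=0$.

We first represent $u$ by an integral. If $\beta=1$ let $\ell$ be the
segment from $0$ to $x$. Otherwise let $\ell$ be the path that leaves $x$
along this segment, circles $0$ once and returns. Given a convergent series
$\mu=\sum_{p\ge0}m_p\tau^{\beta+p-1}$, put
$$I(\omega)=\int_\ell F^-_\omega\,\mu\,d\tau$$
for small $x$. Rescaling $\tau$ by $x$ shows that $x^{-\alpha}I$ is
holomorphic. If $\eps_1(\omega)=0$ then $F^-_\omega$ vanishes at $\tau=x$,
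so differentiating in $x$ produces no boundary term. Hence $I$ is a
solution, by Lemma \ref{rauch}(1).

On the line $y=y_0$ write
$$F^-_{\omega_0}=(x-\tau)^{-1/2}\sum f_{kl}\tau^kx^l,\qquad
u(\omega_0)=x^\alpha\sum g_dx^d,$$
where $f_{00}\ne0$. We have
$\int_\ell\tau^{\beta+p-1}(x-\tau)^{-1/2}d\tau=\kappa_px^{\alpha+p}$, where
$\kappa_p$ is a fixed non-zero multiple of the beta value
$\mathrm B(\beta+p,1/2)$. The $\kappa_p$ are finite and non-zero, and they
decay like $p^{-1/2}$. So $|\kappa_{p+k}/\kappa_p|\le K$ for a constant $K$
and all $p,k\ge0$. The equation $I(\omega_0)=u(\omega_0)$ on $y=y_0$ reads
$$\sum_{p+k+l=d}f_{kl}\,\kappa_{p+k}\,m_p=g_d\qquad(d\ge0).$$
This determines the $m_p$ recursively, and $\sum|\kappa_pm_p|x^p$ is
majorized by
$$\Big(\sum|g_d|x^d\Big)\Big/
\Big(|f_{00}|-K\sum_{k+l>0}|f_{kl}|x^{k+l}\Big).$$
So $\mu$ converges on some punctured disc $0<|\tau|<\rho$. By Lemma
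\ref{leading}(2), applied to $u-I$, we have $u=I$.

Now let $\omega$ be an algebraic section of $\sF$. Keep $x$ small and fixed.
The integral continues $u(\omega)$ analytically along every path of $y$ in
$\Delta$ that avoids $\ell$, because $\mu$ is only needed on $\ell$. In this
way bring $y$ into a small disc $\Delta'$ about $x$ that lies in
$0<|\tau|<\rho$. Then let $y$ travel around $x$, deforming $\ell$ as
necessary, until it has traced a closed loop in $\Omega$.

The part of $\ell$ in $\Delta'$ contributes to $I(\omega)$ a non-zero
constant times the integral of $F_\omega^-\mu\,d\tau$ along an arc that
crosses the annulus over $\Delta'$ once. (When $\beta\ne1$ the constant
contains the factor $e^{2\pi\sqrt{-1}\beta}-1$.) The loop acts by a non-zero
power of the Dehn twist. So it adds to $I(\omega)$ a non-zero multiple of
$J_\mu(\omega)$, and it fixes $J_\mu(\omega)$. An algebraic function has
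only finitely many branches, so $J_\mu(\omega)=0$. This holds on an open
subset of $\Omega$, and algebraic sections generate $\sF$. So $\mu=0$, by
Lemma \ref{complete}, and $u=0$.
\end{proof}

\section{Morphisms of $\Q$-Hodge structures}\label{morphisms}

In the next two results $S'$ is a connected \'etale $S$-scheme,
$\{Y_s\}_{s\in S'}$ is a family of surfaces and
$\psi:\TT\to\{H^2(Y_s,\Q)\}$ is a morphism of variations of Hodge structure
over $S'$. By Lemma \ref{irreducible}, any such morphism is zero or
injective.

\begin{lemma}\label{products}
If $Y_s=C'_s\times E'_s$, where $E'_s$ is an elliptic curve, then $\psi=0$.
\end{lemma}
\begin{proof}
Otherwise $\psi$ embeds $\TT$ in $H^1(C'_s)\otimes H^1(E'_s)$. Since $\sF$
has rank at least $2$, it has a non-zero local section $\omega$ with
$\eps_1(\omega)=0$, and then $\nabla_1\psi\omega$ has type $(2,0)$. Its
component in $H^{1,0}(C'_s)\otimes H^{0,1}(E'_s)$ vanishes, so $\nabla_1$
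preserves $H^{1,0}(E'_s)$. Hence $\nabla_1^2$ maps $\sF$ into
$\TT^{2,0}\oplus\TT^{1,1}$. This contradicts Lemma \ref{rauch}(2), because
$\eps_1\ne0$ on $\sF$.
\end{proof}

\begin{proposition}\label{variational}
If $\{Y_s\to C'_s\}$ is a level family then every $\psi_s$ is fibred.
\end{proposition}
\begin{proof}
The slices sweep out an open subset of $S$. So, by Lemma \ref{closed}, it is
enough to consider a very general point $s_0\in S'$ lying over a point
$(x_0,y_0)$ of a slice $\Omega$. We can suppose that $S'$ is finite over a
Zariski open subset of $S$.

Let $b$ be a ramification point of $C'_s\to M$ that does not lie over a
cusp, and let $\tau_b(s)$ be its period ratio in an integral marking. Either
$\tau_b$ does not depend on $x$ and $y$, or its restriction to the slice has
non-zero differential at $s_0$. In the second case say that $b$
\emph{moves}. Suppose that $b$ moves, let $\sigma\in\Gamma$ generate its
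inertia group, of order $e$, and put $\psi'=(1-\sigma^*)\psi$. The first two
steps show that $\psi'_{s_0}$ is fibred. In them we can assume that
$\psi'\ne0$, and we work on the slice.

\smallskip
\emph{Step 1: a functional equation.} On a sheet $Q$ next to $b$, whose
variable we call $\tau'$, the expansion (\ref{puiseux}) gives
$$F^Q_{\psi'\omega}(\tau')=\sum_{k=1}^{e-1}(\tau'-\tau_b)^{k/e-1}u_k(\omega),$$
where the $u_k$ are holomorphic in $(\tau',x,y)$ and not all zero. Fix
$\tau'$. Since $\psi'$ is flat and preserves Hodge types, the converse in
Lemma \ref{lift} shows that the left hand side is a solution. It is
algebraic for the same reason as $F^-_\omega(c)$ is, because a flat map
between bundles with regular connexions is algebraic \cite{De70}. Each term
on the right is a constant linear combination of the left hand sides for the
$e$ sheets at $b$. So each term is an algebraic solution.

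By Lemma \ref{leading}(1), the product
$\partial_1\tau_b\cdot\partial_2\tau_b$ vanishes on a general level curve of
$\tau_b$, and hence identically. By symmetry we can suppose that
$\tau_b=\phi(x)$, where $\phi'(x_0)\ne0$. Now take $\tau'=\phi(c)$, with $c$
near $x_0$, and apply Proposition \ref{solutions} to each term. Writing
$\tau$ for $c$, we get
\begin{equation}\label{functional}
F^Q_{\psi'\omega}(\phi(\tau))=\lambda(\tau)F^-_\omega(\tau)
\qquad(\omega\in\sF),
\end{equation}
where $\lambda$ does not depend on $x$, $y$ or $\omega$. Taking
$\omega=\omega_0$ and multiplying by $(\tau-x)^{1/2}$ shows that $\lambda$
is holomorphic near $x_0$. It is not identically zero.

\smallskip
\emph{Step 2: $\phi$ and $\lambda$ come from an isogeny.} Choose a disc
$\Delta'\ni x_0$ on which $\lambda$ is holomorphic and $\phi$ is
holomorphic and injective. Put $\nu_1=\lambda\phi'$ and $\nu_2=\phi\nu_1$.
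We claim that
\begin{equation}\label{linear}
\nu_i=p_i+q_i\tau\qquad\textrm{with }p_i,q_i\in\Q .
\end{equation}

Fix a general $c\in\Delta'$. After a ramified base change, the punctured
disc given by $x=c$ and $0<|y-c|\ll1$ has finitely many lifts
$\DD^*\to S'$. Along each of them the branch points of $C'_s\to M$ have
limits as $y\to c$. Take a circle $\gamma$ about $c$ that is so small that
no point of the closed disc bounded by $\phi(\gamma)$, except perhaps
$\phi(c)$, lies over one of these limits.

Both sides of (\ref{functional}) can be continued analytically along every
path in $\Delta'\times\Omega$ that stays over the image of $S'$ and avoids
the branch loci of the sheets. These conditions define a connected dense
open set. So (\ref{functional}) holds for $\tau$ along $\gamma$ and for $s$
near a point of one of the lifts $\DD^*$ at which $y$ is very close to $c$.
Some multiple $m\phi(\gamma)$ lifts, by continuation of $Q$, to a loop
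$\gamma'$ in $C'_s$ along which the marking is single-valued. The marking
sweeps out two tori $\delta'_1,\delta'_2$ above $\gamma'$, and
(\ref{functional}) gives
\begin{equation}\label{periods}
\int_{\delta_i'}\psi'\omega=mJ_{\nu_i}(\omega).
\end{equation}

These tori are vanishing cycles. To see this, normalize $M\times\DD$ in the
family of curves $C'_s$. After a further base change the result is
generically unramified along $M\times\{0\}$. Resolve this surface, pull back
the universal curve and resolve again over the cusps. We get a smooth
threefold $\mathcal Y$, projective over $\DD$, that extends $\{Y_s\}$. By
the choice of $\gamma$, the loop $\gamma'$ specializes to a multiple of the
boundary of a disc in the normalization of a component of the central curve.
The elliptic fibration is topologically trivial over that disc. So
$\delta'_i$ is homologous to zero in $\mathcal Y$.

By the local invariant cycle theorem \cite{Cl}, a class in $H^2(Y_s,\Q)$
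that is invariant on $\DD^*$ comes from $\mathcal Y$, so it vanishes on
$\delta'_i$. By (\ref{PL}), the rational linear form
$v\mapsto\int_{\delta'_i}\psi'v$ on $\TT_s$ therefore vanishes wherever
$\delta_1$ and $\delta_2$ do. So it equals $m(p_i\delta_1+q_i\delta_2)$ for
some $p_i,q_i\in\Q$. This relation is flat, so (\ref{periods}) and Lemma
\ref{complete} give (\ref{linear}).

Now give the annulus the marking $(p_1e_1+q_1e_2,\ p_2e_1+q_2e_2)$. Its
period ratio is the non-constant function $\nu_2/\nu_1=\phi(\tau)$, and the
integral of $\omega$ along its first vector is
$\nu_1F_\omega\,d\tau=\lambda F_\omega\,d\phi$. So (\ref{functional}) says
that $F^Q_{\psi'\omega}=\frac12(F^{P_1}_\omega-F^{P_2}_\omega)$ for two
sheets $P_1,P_2$ with this marking. By Lemma \ref{criterion},
$\psi'_{s_0}$ is fibred.

\smallskip
\emph{Step 3: averaging.} The elements $g\in\Gamma$ for which
$(1-g^*)\psi_{s_0}$ is fibred form a subgroup, because
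$1-g_1^*g_2^*=(1-g_1^*)+g_1^*(1-g_2^*)$. It contains the normal subgroup
$\Gamma_0$ generated by the inertia groups of the points that move. So, if
$\psi_0$ is the average of $g^*\psi$ over $\Gamma_0$, then $\psi-\psi_0$ is
fibred at $s_0$.

The covers $C'_s/\Gamma_0\to M$ do not vary with $x$, so $\nabla_1$
preserves the bundle of $\Gamma_0$-invariant holomorphic $2$-forms on $Y_s$.
If $\psi_0$ were injective then $\nabla_1$ would preserve $\sF$, contrary to
Lemma \ref{rauch}(2). So $\psi_0=0$ and the proposition follows.
\end{proof}

\begin{theorem}\label{main}
Let $s$ be a very general point of a Hurwitz family that satisfies
(\ref{assume}). Then, for every elliptic surface $Y$, every morphism of
$\Q$-Hodge structures $\psi:\TT_s\to H^2(Y,\Q)$ is fibred. It is zero if
$j_Y$ is constant.

In particular, if $h\ge2$ and $X$ is very general in $\sje_{h,q}$, then
these statements hold for every morphism $T(X)\to H^2(Y,\Q)$.
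\end{theorem}
\begin{proof}
The image of $\psi$ lies in $T(Y)$. If $\beta:Y_1\dashrightarrow Y$ comes
from a finite base change then $\psi=(\deg\beta)^{-1}\beta_*\beta^*\psi$, so
we can replace $Y$ by $Y_1$. We can therefore suppose that $Y$ is Jacobian,
and that it is either the product of a curve and an elliptic curve or the
pull-back of the universal curve to a Galois cover of $M$. These surfaces
are the members of countably many algebraic families $\{Y_v\}_{v\in V}$,
each of which is a family of products or a level family.

By \cite{CDK}, the triples $(s,v,\psi)$ in which $\psi:\TT_s\to H^2(Y_v,\Q)$
is a morphism of Hodge structures form countably many irreducible algebraic
varieties $R$, each finite over $S\times V$. Remove from $S$ the images of
all those $R$, for all $V$, that do not dominate it. If $R$ does dominate
$S$ then a dense open subset of $R$ is smooth over $S$, and so is covered by
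locally closed subvarieties $S'$ that are \'etale over $S$. Lemma
\ref{products} and Proposition \ref{variational} give the conclusion on this
open subset. Flatness and Lemma \ref{closed} extend it to $R$.

The last statement follows from Lemmas \ref{necks exist} and
\ref{irreducible}.
\end{proof}

\begin{corollary}\label{hodge}
Suppose that $X$ is very general in $\sje_{h,q}$, with $h\ge2$, or in any
Hurwitz family that satisfies (\ref{assume}) and has no non-zero even forms.
Then the Hodge conjecture holds for $X\times Y$ whenever $Y$ is a surface
that is not of general type.
\end{corollary}
\begin{proof}
The Lefschetz $(1,1)$ and hard Lefschetz theorems account for the Hodge
classes in every K\"unneth component except $H^2\otimes H^2$. There a Hodge
class is a combination of products of divisors plus a morphism
$T(X)\to T(Y)$. If $Y$ is elliptic then this morphism is algebraic, by the
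theorem and because the projectors onto $T(X)$ and $T(Y)$ are algebraic.
Otherwise $p_g(Y)\le1$, and the morphism is zero because $T(X)$ is simple.
\end{proof}

\section{A family without a neck}\label{example}

Let $A$ and $B$ be very general polynomials in $z$ of degrees $4$ and $6$.
In this section $x,y$ are Weierstrass co-ordinates and $X\to\PP^1$ is the
surface
$$y^2=x^3+Bx^2+A^3x .$$
Its singular fibres are $4I_6+12I_1$. Its holomorphic $2$-forms are
$\omega=l\,dz\wedge dx/y$, where $l$ is a polynomial of degree at most $1$.

\begin{proposition}\label{counterexample}
These surfaces form a Hurwitz family with $r=8$ and without non-zero even
forms. Nevertheless, there are an elliptic surface $Y$ and a morphism
$T(X)\to T(Y)$ that is not fibred. So the neck cannot be omitted from the
hypotheses of Theorem \ref{main}.
\end{proposition}
\begin{proof}
The surface $X$ is the twist by $B$ of the pull-back of
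$E^{(t)}:y^2=x^3+x^2+tx$ along $t=A^3/B^2$. Up to a M\"obius transformation,
$t$ is the $j$-invariant of a general rational elliptic surface. So, away
from $t=0,\infty$, it has eight simple critical points $a_i$, whose values
$\theta_i$ vary independently. Its Galois group is $\mathfrak S_{12}$, by
Lemma \ref{Dn}. If $\omega\ne0$ were even then $l^2/(B\,t'(z)^2)$ would be
invariant under the local involution at $a_1$, and so would lie in $\C(t)$.
But this function has a pole at some $a_i$ and at no other point of the same
fibre of $t$. This proves the first statement.

Consider the triples $(\lambda,v,w)$, where $v$ and $w$ are polynomials in
$z$ of degrees at most $3$ and $2$, such that
\begin{equation}\label{lines}
v^2=w^3+\lambda Aw+B .
\end{equation}
They correspond to the $240$ lines on the del Pezzo surfaces of degree $1$
in a Gauss--Eisenstein pencil. They form a finite \'etale cover of the
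$\lambda$-line away from $\lambda=0$ and $\lambda^3=-27/(4\theta_i)$. Let
$C'$ be the completion of a component of this cover, and let $Y\to C'$ be
the Jacobian surface with fibres
$$E'_\lambda:\ \eta^2-(1+\lambda\xi)\eta+\xi^3=0 .$$
Let $Z$ be the double cover of $\PP^1\times C'$ given by
$x^2+(B-v^2)x+A^3=0$. It maps rationally to $X$ by $y=xv$, and to $Y$ by
$\xi=A/w^2$ and $\eta=x/w^3$. Let $\psi:T(X)\to T(Y)$ be the resulting
morphism.

We check that $\psi\ne0$. The map $(\lambda,A,v,w)\mapsto(\lambda,A,B)$
between affine spaces is dominant and generically finite, so we can take
$(\lambda,A,v,w)$ to be general. Write a dot for $d/d\lambda$. On $Z$ we
have
$$\omega=\frac{2l\dot v\,dz}{w^3}\wedge\frac{d\lambda}{2\eta-1-\lambda\xi}.$$
The residue theorem for $l\dot v\,dz/(w(A-\xi w^2))$ shows that the trace of
this form to $Y$ is
$$-2\Big(\sum_{w(z)=0}\frac{l\dot v}{Aw'}\Big)
\frac{d\xi\wedge d\lambda}{2\eta-1-\lambda\xi}.$$
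If this vanishes for every $l$ then $w$ divides $\dot v$. Differentiating
(\ref{lines}) gives $2v\dot v=(3w^2+\lambda A)\dot w+Aw$. So $\dot w=cw$ for
a scalar $c$, and $v$ divides the non-zero quartic $3cw^2+(1+c\lambda)A$.
But a general cubic divides no member of a given pencil of quartics. So
$\psi\ne0$.

Suppose that $\psi$ is fibred, and continue (\ref{sum}) analytically over
$\fH$. The right hand side can be singular only at points whose elliptic
curve is isogenous to some $E^{(\theta_i)}$. The left hand side can be
singular only at points whose curve is isogenous to $E'_\lambda$, where
either $\lambda^3=-27/(4\theta_i)$ or $\lambda$ lies in a finite set that is
independent of $A$ and $B$. These two sets of points are disjoint. Indeed,
since the $\theta_i$ are very general, a common point would force
$j(E^{(\theta)})$ and $j(E'_\lambda)$ to satisfy a modular equation
identically on $\lambda^3=-27/(4\theta)$. Letting $\theta\to\infty$ would
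then give an isogeny between the curves with $j=1728$ and $j=0$, which is
absurd.

So (\ref{sum}) is single-valued on $\fH$ and equals the average of its
branches. Now the sum of $F^P_\omega$ over the branches of one sheet $P$
vanishes. To see this we can take $P$ to be integral. The sum is then a cusp
form of weight $3$ for the monodromy group of $X$, so it defines an even
holomorphic $2$-form on $X$, which is zero. Hence $\psi=0$, a contradiction.
\end{proof}

\section{Dominant maps and generic Torelli}

In this section $h\ge2$ and $X$ is very general in $\sje_{h,q}$. In
particular, the $N$ curves $X_{a_i}$ are pairwise non-isogenous and have no
complex multiplication. Recall that $n=12\chi\ge12$.

\begin{theorem}\label{dominant}
Let $Y\to C'$ be an elliptic surface and $\psi:T(X)\to T(Y)$ a non-zero
morphism of $\Q$-Hodge structures. Then \emph{either}
\begin{enumerate}
\item $\psi\in\Q\,\alpha^*$ for a dominant rational map
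$\alpha:Y\dashrightarrow X$ that takes fibres to fibres, \emph{or}
\item $\deg j_Y\ge n(n-1)$ and $p_g(Y)>h$.
\end{enumerate}
\end{theorem}
\begin{proof}
A multisection gives a dominant rational map from $Y$ to its Jacobian, and
this induces an isomorphism on transcendental cohomology. So we can suppose
that $Y$ is Jacobian. By Theorem \ref{main}, $j_Y$ is not constant and there
is a relation (\ref{sum}). After rescaling the markings, the lattices of the
$P_k$ belong to a list $\Lambda_1,\dots,\Lambda_m$ of which no two are
homothetic.

Let $V_l\cong\Q^n$ be the vector space spanned by the sheets with lattice
$\Lambda_l$, where negating a marking negates the vector. These sheets
branch exactly at the points of $\fH$ where the elliptic curve defined by
$\Lambda_l$ is one of the $X_{a_i}$. By our assumption on the $X_{a_i}$,
the branch loci for different $l$ are disjoint. So, by Lemma \ref{Dn}, the
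monodromy group of $V=\bigoplus V_l$ is $W=W(D_n)^m$, and the $V_l$ are
pairwise non-isomorphic irreducible representations of it.

The linear map that sends a sheet $P$ to $(\omega\mapsto F^P_\omega)$ has a
$W$-invariant kernel that contains no $V_l$. So it is injective on $V$. Let
$v\in V$ be the vector given by (\ref{sum}). The branches of $Q$ map
equivariantly onto the orbit $Wv$, so that
$$|Wv|\le2\deg j_Y .$$

Suppose first that $v$ has only one non-zero co-ordinate. After rescaling,
$F^Q_{\psi\omega}=F^P_\omega$ for a single sheet $P$. The injectivity just
proved holds for every list of lattices, so $P$ is uniquely determined by
$Q$. Therefore the map $Q\mapsto P$ and the isogeny from the proof of Lemma
\ref{criterion} are single-valued on $C'$. They define $\alpha$.

Now suppose that $v$ has at least two non-zero co-ordinates. If they occur
in different summands then $|Wv|\ge4n^2$. If there are $k$ of them, all in
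one summand, then $|Wv|\ge2^k\binom nk$ for $k<n$ and $|Wv|\ge2^{n-1}$ for
$k=n$. In every case $|Wv|\ge2n(n-1)$, so $\deg j_Y\ge n(n-1)$.

It remains to bound $p_g(Y)$. Say that $v$ has a non-zero component in
$V_1$. At least $n-1$ of the $n(n-1)$ reflexions in the first factor of $W$
move $v$. These reflexions are all conjugate, so each of them moves at least
$|Wv|/n\ge2(n-1)$ points of $Wv$. Hence the cover of $\fH$ formed by the
integral sheets of $Y$ has total ramification at least $n-1$ over each of
$N$ points, whose $j$-invariants are distinct and different from $0$ and
$1728$.

Let $g_4,g_6$ be the coefficients of the minimal Weierstrass equation of
$Y$, and put $\chi'=\chi(\sO_Y)$ and $q'=g(C')$. Then
$3g_6\,dg_4-2g_4\,dg_6$ is a non-zero section of a line bundle of degree
$10\chi'+2q'-2$. Take a point of $C'$ over one of these $N$ values, at which
$j_Y$ has local degree $e$. If its fibre is smooth then it contributes
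$2e-2$ to the ramification, and the section vanishes there to order $e-1$.
Otherwise its fibre has type $I_0^*$, it contributes at most $2e-1$, and the
section vanishes to order $e+4$. Therefore
$$10(p_g(Y)+1)>10\chi'+2q'-2\ge\tfrac12N(n-1)>5N\ge10(h+1),$$
and $p_g(Y)>h$.
\end{proof}

\begin{remark}
The bound $n(n-1)$ is attained. Let $C'$ parametrize unordered pairs of
distinct points $P_1,P_2\in C$ together with an isomorphism
$X_{P_1}\cong X_{P_2}$, and let $Y\to C'$ have this common curve as its
fibre. Then $C'$ is irreducible, because $W(D_n)$ is transitive on roots,
and $\deg j_Y=n(n-1)$. The formula
$F_{\psi\omega}=F^{P_1}_\omega+F^{P_2}_\omega$ defines a fibred morphism
$\psi$. Its vector $v$ has two non-zero co-ordinates, so (1) fails.
\end{remark}

\begin{corollary}\label{torelli}
Let $h\ge2$, let $X$ be very general in $\sje_{h,q}$ and let $Y$ be any
elliptic surface with $p_g(Y)\le h$. If there is a non-zero morphism of
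$\Q$-Hodge structures $T(X)\to T(Y)$ then the Jacobian of $Y$ is isomorphic
to $X$. In particular, $X$ is determined among all Jacobian elliptic
surfaces by the unpolarized $\Q$-Hodge structure on $T(X)$, or on
$H^2_{prim}(X,\Q)$.
\end{corollary}
\begin{proof}
We can suppose that $Y\to C'$ is Jacobian. Case (1) of the theorem holds, so
$Y$ is isogenous to the pull-back of $X$ along a map $C'\to C$, of degree
$d$ say. The geometric genus of this pull-back is $d\chi+g(C')-1$, and it is
at most $h=\chi+q-1$. So $d=1$, and $Y$ is isogenous to $X$ over $C$. The
monodromy group of $X$ is $SL_2(\Z)$, and every lattice in $\Q^2$ that it
preserves is a multiple of $\Z^2$. Therefore $Y\cong X$.
\end{proof}

\begin{thebibliography}{EGW}
\bibitem[AZ]{AZ} V. Alexeev and Y. Zhang,
\emph{Periods of elliptic-elliptic surfaces}, arXiv:2612.35376.
\bibitem[BP]{BP} F. Bardelli and G. P. Pirola,
\emph{Curves of genus $g$ lying on a $g$-dimensional Jacobian variety},
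Invent. Math. 95 (1989).
\bibitem[Bu]{Bu} N. Buskin,
\emph{Every rational Hodge isometry between two K3 surfaces is algebraic},
J. reine angew. Math. 755 (2019).
\bibitem[CDK]{CDK} E. Cattani, P. Deligne and A. Kaplan,
\emph{On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).
\bibitem[Ch]{Ch} K. Chakiris,
\emph{A Torelli theorem for simply connected elliptic surfaces with a
section and $p_g\ge2$}, Bull. Amer. Math. Soc. 7 (1982).
\bibitem[Cl]{Cl} C. H. Clemens,
\emph{Degeneration of K\"ahler manifolds}, Duke Math. J. 44 (1977).
\bibitem[De70]{De70} P. Deligne,
\emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers},
Lecture Notes in Math. 163, Springer, 1970.
\bibitem[De72]{De72} P. Deligne,
\emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).
\bibitem[EGW]{EGW} P. Engel, F. Greer and A. Ward,
\emph{Periods of elliptic surfaces with $p_g=q=1$}, arXiv:2308.04563.
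\bibitem[KK]{KK} A. Kokotov and D. Korotkin,
\emph{A new hierarchy of integrable systems associated to Hurwitz spaces},
arXiv:math-ph/0112051.
\bibitem[LR]{LR} J. B. Lewis and V. Reiner,
\emph{Circuits and Hurwitz action in finite root systems},
arXiv:1603.05969.
\bibitem[SB1]{SB1} N. I. Shepherd-Barron,
\emph{Generic Torelli and local Schottky theorems for Jacobian elliptic
surfaces}, arXiv:2009.03633.
\bibitem[SB2]{SB2} N. I. Shepherd-Barron,
\emph{Generic Torelli with denominators for elliptic surfaces},
arXiv:2405.01129.
\bibitem[Vo]{Vo} C. Voisin,
\emph{Schiffer variations and the generic Torelli theorem for
hypersurfaces}, Compositio Math. 158 (2022).
\end{thebibliography}
\end{document}
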